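\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\sG}{\mathsf G}
\newcommand{\sM}{\mathsf M}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\CO}{\mathcal O}
\newcommand{\CA}{\mathcal A}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CP}{\mathcal P}
\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
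\newcommand{\br}{\bar\rho}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Lift}{\operatorname{Lift}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Deformations of local systems and the Eisenstein ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\ssec{}
This paper computes the congruences between cusp forms and regular Eisenstein series over a function field.

Let $X$ be a curve over a finite field, $G$ a reductive group and $\sG$ its Langlands dual. Braverman and Gaitsgory \cite{BG} proved a conjecture of Drinfeld about the classical Eisenstein series of a regular local system for the maximal torus of $\sG$. It is a family of Hecke eigensheaves, whose base is the space of deformations of that local system inside a Borel subgroup. The special fiber is the compactified Eisenstein series. On the level of functions, the two differ by the $L$-function of the nilradical.

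Now take the coefficients to be $\ell$-adic integers. A reducible local system modulo $\ell$ can then be deformed in the directions of a parabolic subgroup and of its opposite at once. Some of these deformations are irreducible, and they correspond to cusp forms. So the cuspidal spectrum meets the Eisenstein spectrum, and one would like to know their scheme-theoretic intersection. Over $\mathbb Q$, for $GL_2$, this is the problem of the Eisenstein ideal \cite{Ma1,MW}.

\ssec{}
There is a natural guess. The constant term of a normalized Eisenstein series along a maximal parabolic is a sum of terms, each divisible by the $L$-function $L_\sP$ of the nilradical of some maximal parabolic $\sP\subset \sG$. Modulo all the $L_\sP$, the series therefore looks like a cusp form. We prove that this accounts exactly for the congruences:

\medskip

{\it Inside the space of Eisenstein parameters, the scheme-theoretic intersection with the cuspidal spectrum is cut out by the $L$-functions $L_\sP$ of the maximal parabolics containing the given Levi subgroup.}

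\medskip

This follows from a presentation of the cuspidal Hecke algebra itself. Each $L_\sP$ extends to a function $D_\sP$ on the space of deformations inside $\sG$, and the $D_\sP$ are the equations of the cuspidal locus. No assumption is made on the sizes of the Selmer groups or on the orders of vanishing of the $L$-functions, and no auxiliary ramification is added. As a consequence, we obtain lower bounds for the number of cusp forms congruent to a given Eisenstein series. For a maximal Levi subgroup of $GL_n$ the bound is exponential in the ranks of the Selmer groups.

\ssec{}
For an irreducible local system modulo $\ell$, de Jong \cite{dJ} observed that finiteness of the deformation ring implies its flatness, by a count of equations. See \cite{BHKT} for general reductive groups. We follow the same plan, but in the reducible case the count breaks down, because the deformation space has components of excess dimension. What replaces it is a Cohen--Macaulay property of certain rings of torus invariants, Theorem~\ref{CM}.

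Irreducible lifts of reducible local systems were constructed by Fakhruddin, Khare and Patrikis \cite{FKP}, for large $\ell$ and with additional ramification. After inverting $\ell$, the ring of functions on the space of arithmetic local systems was described by Gaitsgory, Lin and Reeves \cite{GLR}. Our use of weights is of the same kind as theirs.

That congruences force $L$-values to vanish goes back to Ribet \cite{Ri} and Wiles \cite{Wi}; see \cite{BC} for several constituents. Theorems of the form $R=\BT$ at Eisenstein primes over number fields can be found in \cite{CE,BK,WWE}. For the Eisenstein ideal of Drinfeld modular curves see \cite{PW}. We do not know of an earlier formula for the Eisenstein quotient over a function field in semisimple rank greater than one.

\ssec{}
There are three limitations. The prime $\ell$ is odd. As in \cite{BG}, the local system is assumed to be regular; for $GL_n$ this means in particular that its constituents are distinct. Finally, although the main theorem holds for every split reductive $\sG$, it is a statement about local systems, and we translate it into one about automorphic forms only for $GL_n$.

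\section{Background and overview}

\ssec{Notation and conventions}
Let $X$ be a smooth geometrically connected curve over $\mathbb F_q$, either complete or affine. Let $\ol X$ be its base change to $\ol{\mathbb F}_q$, and $\Fr$ the geometric Frobenius. Set $\pi=\pi_1(X)$. We normalize $\deg:\pi\to\wh\BZ$ so that $\Fr$ has degree $1$, and fix $\phi\in\pi$ of degree $1$.

Let $\ell\nmid q$ be an odd prime. Let $\CO\subset\Ql$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with uniformizer $\varpi$ and residue field $k$. A {\it coefficient ring} is a complete Noetherian local $\CO$-algebra $S$ whose residue field is finite over $k$. For a group scheme $H$, we write $\wh H(S)$ for the kernel of $H(S)\to H(S/\fm_S)$.

Let $\sG$ be a split connected reductive group over $\CO$, and $\sM\ne\sG$ a Levi subgroup containing a split maximal torus. Let $\sZ\supset\sZ_0$ be the maximal central tori of $\sM$ and $\sG$, and set $r=\dim(\sZ/\sZ_0)$. The Lie algebra $\fg$ is the sum of its weight spaces $\fg_\alpha$ for $\sZ$. The parabolics containing $\sM$ are the subgroups $\sP_\lambda$ attached to cocharacters $\lambda$ of $\sZ$. The nilradical of the Lie algebra of $\sP=\sP_\lambda$ is
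$$\fn_\sP=\bigoplus_{\langle\alpha,\lambda\rangle>0}\fg_\alpha .$$
Let $\CP$ be the finite set of maximal proper parabolics containing $\sM$.

A homomorphism into a reductive group over a field is {\it irreducible} if, over the algebraic closure, its image lies in no proper parabolic.

\ssec{Regular local systems} \label{regular}
We fix a continuous homomorphism $\br:\pi\to\sM(k)$, and assume that it is {\it regular} in the following sense:
\begin{itemize}
\item[(i)] $\br$ is irreducible in $\sM$;
\item[(ii)] $H^0(X,\fg_{\br})=\fz_k$, where $\fz=\on{Lie}(\sZ)$;
\item[(iii)] $H^3(X,\fg_{\br})=0$.
\end{itemize}
By (ii), the centralizer of $\br$ in $\sG_k$ is smooth, with identity component $\sZ_k$. Condition (iii) is empty for affine $X$. For complete $X$ it says that $\fg^*_{\br}(1)$ has no invariants, so in particular $q\not\equiv1$ modulo $\ell$.

For $\sG=GL_n$ we have $\br=\br_1\oplus\dots\oplus\br_m$. Then (i) and (ii) say that the $\br_i$ are absolutely irreducible and pairwise non-isomorphic. For complete $X$, (iii) says that $\br_i\not\simeq\br_j(1)$ for all $i,j$.

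\ssec{The three rings}
A {\it lift} is a continuous homomorphism $\rho:\pi\to\sG(S)$ reducing to $\br$. To remove the unramified central twists, we always require the image of $\rho(\phi)$ in the torus $\sG/[\sG,\sG]$ to have finite order prime to $\ell$. We call this requirement the {\it normalization}. Lifts form a Noetherian formal scheme $\Lift$, on which $\wh\sG$ and $\sZ$ act by conjugation. We define:
\begin{itemize}
\item $R$, the ring of functions on $\Lift$ invariant under $\wh\sG$ and $\sZ$;
\item $\Lambda$, the ring classifying $\sM$-valued lifts up to $\wh\sM$-conjugacy;
\item $\BT$, the image of $R$ in $\prod_\rho\Ql$, where $\rho$ runs over the lifts to rings of integers of finite extensions of $\CO[1/\ell]$ that are irreducible over $\Ql$.
\end{itemize}
Thus $\Spec\Lambda$ is the space of Eisenstein parameters near $\br$. We will see that the restriction map $R\to\Lambda$ is surjective. The {\it Eisenstein ideal} $I\subset\BT$ is the image of its kernel, so that $\BT/I=\BT\otimes_R\Lambda$.

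\ssec{$L$-functions} \label{L functions}
Let $\CF$ be a local system of free modules over a coefficient ring $S$. The complex $R\Gamma(X,\CF)$ is the fiber of $1-\Fr$ acting on the perfect complex $R\Gamma(\ol X,\CF)$. So it is perfect, has Euler characteristic zero, and commutes with change of coefficients.

Suppose that $H^0$ and $H^3$ of $\CF/\fm_S\CF$ on $X$ vanish. Then $R\Gamma(X,\CF)$ is represented by a square matrix placed in degrees $1$ and $2$. Let $L(\CF)\in S$ be its determinant. It is defined up to a unit and is multiplicative in direct sums. Up to a unit it equals $\det(1-\Fr,R\Gamma(\ol X,\CF))^{-1}$. By duality and the trace formula, this is the value at $s=1$ of the $L$-function of $\CF^*$ on $X$, again up to a unit.

We apply this to the universal $\sM$-valued lift, and obtain elements of $\Lambda$:
$$L_\alpha=L(\fg_\alpha)\quad(\alpha\ne0),\qquad\quad L_\sP=L(\fn_\sP)=\prod_{\fg_\alpha\subset\fn_\sP}L_\alpha .$$
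Our main result is the following.

\begin{thm} \label{main} \hfill

\smallskip
\noindent{\em (1)} The ring $\BT$ is finite and free over $\CO$. The kernel of $R\to\BT$ is generated by determinants $D_\sP$, one for each $\sP\in\CP$, defined in Sect.~\ref{def D}. The image of $D_\sP$ in $\Lambda$ is $L_\sP$, up to a unit.

\smallskip
\noindent{\em (2)} We have $\ \BT/I\simeq\Lambda/(L_\sP\mid\sP\in\CP)$.
\end{thm}

\ssec{Cusp forms}
Let $\sG=GL_n$. Consider the cuspidal automorphic representations of $GL_n$ over $\mathbb F_q(X)$ that are unramified on $X$ and have central character of finite order. We require the value of this character on $\phi$, defined by class field theory, to have order prime to $\ell$.

Let $\on{Cusp}(\br)$ be the set of those whose Satake polynomials reduce to the characteristic polynomials of $\br(\Fr_x)$ for all closed points $x\in X$. The {\it cuspidal Hecke algebra} is the $\CO$-subalgebra of $\prod_{\on{Cusp}(\br)}\Ql$ generated by the coefficients of the Satake polynomials.

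Let $L_{ij}\in\Lambda$ be the Rankin--Selberg $L$-value $L(\on{Hom}(\rho_j,\rho_i))$, where $\rho_i$ is the universal deformation of $\br_i$.

\begin{thm} \label{GLn}
The set $\on{Cusp}(\br)$ is finite, and the cuspidal Hecke algebra equals $\BT$. Its quotient by the Eisenstein ideal is
$$\Lambda\Big/\Bigl(\ \prod_{i\in J,\ j\notin J}L_{ij}\ \Bigm|\ \emptyset\ne J\subsetneq\{1,\dots,m\}\Bigr).$$
\end{thm}

In particular, $|\on{Cusp}(\br)|$ is the rank of $\BT$. It can be estimated as follows.

\begin{cor} \label{counting} \hfill

\smallskip
\noindent{\em (1)} Let $\sG=GL_n$ and $m=2$. Let $a$ and $b$ be the dimensions of $\on{Ext}^1_\pi(\br_2,\br_1)$ and $\on{Ext}^1_\pi(\br_1,\br_2)$. Then
$$|\on{Cusp}(\br)|\ \geq\ \sum_{i=1}^a\sum_{j=1}^b\binom ai\binom bj\binom{i+j-2}{i-1}\ \geq\ (2^a-1)(2^b-1).$$

\smallskip
\noindent{\em (2)} Let $\sG$ be arbitrary and $\sM$ a maximal torus. For a root $\alpha$, let $e_\alpha$ be the multiplicity of $1$ as a root of the characteristic polynomial of $\Fr$ on $H^1(\ol X,\alpha\circ\br)$. Form a list in which each positive root $\alpha$ is repeated $\min(e_\alpha,e_{-\alpha})$ times. Then the rank of $\BT$ is at least the number of linearly independent sublists of length $r$.
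\end{cor}

For $GL_n$ the number in (2) counts the spanning trees of a graph. If all the $L_{ij}$ are non-units, there are therefore at least $n^{n-2}$ cusp forms.

\ssec{Results that we use} \label{facts}
Fix an isomorphism $\Ql\simeq\mathbb C$, with respect to which weights are measured.

\smallskip
\noindent{\bf (A)} Irreducible $\Ql$-local systems of rank $n$ on $X$ with determinant of finite order correspond bijectively to cuspidal representations of $GL_n$, unramified on $X$, with central character of finite order. Frobenius polynomials match Satake polynomials, and these local systems are pure of weight $0$ (\cite{La}, VI.9 and VII.6). By twisting, every irreducible local system is pure of some real weight.

\smallskip
\noindent{\bf (B)} If $\CF$ is pure of weight $w$, then $H^1(\ol X,\CF)$ has weights $\geq w+1$ (\cite{De}, Sect.~3.3).

\smallskip
\noindent{\bf (C)} If $k'$ is finite over $k$, then every continuous homomorphism $\pi\to GL_n(k'(\!(u)\!))$ has finite image on $\pi_1(\ol X)$. This is de Jong's conjecture \cite{dJ}, proved for odd $\ell$ in \cite{Ga}. Nothing else in the proof of Theorem~\ref{main} uses $\ell\ne2$.

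\smallskip
\noindent{\bf (D)} Over an algebraically closed field, a subgroup of $\sG$ that is irreducible in a Levi subgroup is {\it completely reducible}: it lies in a Levi factor of every parabolic containing it. A homomorphism from a finite group $\Gamma$ to $\sG$ has closed conjugacy class if and only if its image is completely reducible (\cite{BMR}, Sect.~3). For given $\Gamma$ there are finitely many closed classes \cite{Mar}.

\smallskip
\noindent{\bf (E)} The ring of invariants of a split torus acting linearly on a polynomial ring over $\CO$ is Cohen--Macaulay \cite{Ho}.

\section{The case of $GL_2$} \label{GL2}

This section shows what the equations look like in the simplest case.

\ssec{}
Let $X$ be complete, and suppose that $\ell$ divides neither $q-1$ nor the class number of $X$. Take $\br=\chi_1\oplus\chi_2$ with $\chi_1/\chi_2$ geometrically non-trivial, and let $\psi$ be the Teichm\"uller lift of $\chi_1/\chi_2$. Then $\Lambda=\CO[\![t-1]\!]$, where the universal ratio of the two characters is $\psi\cdot t^{\deg}$. Theorem~\ref{main} says that
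$$\BT/I\simeq\CO[\![t-1]\!]\big/\bigl(L(\psi,t),\,L(\psi^{-1},t^{-1})\bigr),$$
where $L(\psi,t)=\det(1-t\Fr,H^1(\ol X,\psi))$. The zeros of the two functions have absolute values $q^{-1/2}$ and $q^{1/2}$, so this ring is finite.

\ssec{} \label{two blocks}
Let $v^+$ and $v^-$ be the columns of coordinates on the two $\on{Ext}^1$ groups, of lengths $a$ and $b$. The invariants of the torus are generated by the entries of the matrix $U=v^+(v^-)^{\sf T}$, which has rank at most $1$. The obstruction equations have the form
$$M_+v^+=0,\qquad M_-v^-=0,$$
where $M_\pm$ are square matrices depending on $t$ and $U$. At an irreducible point both $v^+$ and $v^-$ are non-zero, so both determinants vanish. The assertion is that
\begin{equation} \label{presentation GL2}
\BT=\CO[\![t-1,U]\!]\big/\bigl(\textstyle\bigwedge^2U,\ M_+U,\ UM_-^{\sf T},\ \det M_+,\ \det M_-\bigr).
\end{equation}

The difficulty is to show that the right-hand side has no $\ell$-torsion. For $a=b=1$ it is given by two equations in two variables, and finiteness is enough. In general the equations outnumber the variables. Nor can one argue before taking invariants: the expected dimension there is $2$, while the locus $\{\varpi=t-1=v^-=0\}$ has dimension $a$.

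\section{A slice in the space of lifts}

\ssec{}
Every infinitesimal neighborhood of $\br$ in $\Lift$ lies in the scheme $\on{Hom}(\Gamma,\sG)$ for a finite quotient $\Gamma$ of $\pi$, and the point $\br$ is fixed by $\sZ$. So $\sZ$ acts algebraically on these neighborhoods, and functions decompose into convergent sums of weight components. A function $h$ has weight $\chi$ if $h(t\cdot y)=\chi(t)h(y)$. All weights are characters of $\sZ/\sZ_0$.

By \ref{regular}(ii), the space of coboundaries in the tangent space to $\Lift$ is $\fg_k/\fz_k$. Choose weight vectors $y_i$ in the maximal ideal whose differentials restrict to a basis of its dual. Let $\Spf A\subset\Lift$ be their common zero locus. We write $\rho_z$ for the lift given by a point $z$ of $\Spf A$.

Choose also a smooth formal subscheme $Y\subset\wh\sG$ through the unit section, stable under conjugation by $\sZ$, such that $Y\times\wh\sZ\to\wh\sG$ is an isomorphism. For example, take the zero locus of weight zero extensions to $\wh\sG$ of coordinates on $\wh\sZ$.

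\begin{lem} \label{slice} \hfill

\smallskip
\noindent{\em (1)} The map $Y\times\Spf A\to\Lift$, $(u,z)\mapsto u\rho_zu^{-1}$, is a $\sZ$-equivariant isomorphism.

\smallskip
\noindent{\em (2)} If $g\in\wh\sG(S)$ and $g\rho_zg^{-1}=\rho_{z'}$, then $g\in\wh\sZ(S)$ and $z'=g\cdot z$.
\end{lem}

\begin{proof}
Given $\rho$, the equations $y_i(u^{-1}\rho u)=0$ in $u\in Y$ have invertible Jacobian. So they have exactly one solution, which proves (1). For (2), write $g=ut$ with $u\in Y(S)$ and $t\in\wh\sZ(S)$. The points $(u,t\cdot z)$ and $(1,z')$ have the same image, so they coincide.
\end{proof}

It follows that restriction to the slice identifies $R$ with $A^\sZ$.

\ssec{Equations}
Choose a basis of $\bigoplus_{\alpha\ne0}H^1(X,\fg_{\alpha,\br})$ consisting of weight vectors. Index it by a set $\CI$, and let $\alpha_a$ be the weight of $a\in\CI$. Let $d=\dim H^1(X,\fg_{0,\br})$.

\begin{prop} \label{equations}
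There is a $\sZ$-equivariant presentation
$$A=\CO[\![x_1,\dots,x_d,\ v_a\ (a\in\CI)]\!]\big/\bigl(f_a\ (a\in\CI),\ g_1,\dots,g_{d-r}\bigr).$$
Here the $x_i$ and $g_i$ have weight $0$, and $v_a$ and $f_a$ have weight $\alpha_a$. The $f_a$ have no linear terms modulo $\varpi$.
\end{prop}

\begin{proof}
First omit the normalization, and extend the $y_i$ to weight vectors on the larger space of lifts. The slice is then a hull for the deformation functor of $\br$, with tangent space $H^1(X,\fg_{\br})$. Write its ring as the quotient of $\CO[\![x,v]\!]$ by a $\sZ$-stable ideal $\mathfrak j$. Obstruction theory (\cite{Ma2}, Sect.~1.6) gives injections
$$(\mathfrak j/\fm\mathfrak j)^*\hookrightarrow H^2(\pi,\fg_{\br})\hookrightarrow H^2(X,\fg_{\br}),$$
which are $\sZ$-equivariant by naturality.

Each $\fg_{\alpha,\br}$ has Euler characteristic zero on $X$. By \ref{regular}(ii) and (iii), its Betti numbers satisfy $h^2=h^1$ for $\alpha\ne0$, and $h^2=d-\dim\sZ$ for $\alpha=0$. This bounds the number of equations of each weight; if there are fewer, we add zeros. The normalization imposes $\dim\sZ_0$ further equations of weight $0$.
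\end{proof}

\ssec{} \label{attractors}
Let $\lambda$ be a cocharacter of $\sZ$. In $\sG$, the functions of negative $\lambda$-weight cut out $\sP_\lambda$, and those of non-zero $\lambda$-weight cut out its Levi factor. So in $\Lift$ they cut out the lifts with values in these subgroups. The formation of such loci commutes with products. By Lemma~\ref{slice}(1), we obtain:

\smallskip
{\it The lift $u\rho_zu^{-1}$ takes values in $\sP_\lambda$ if and only if $u\in\sP_\lambda$ and $v_a(z)=0$ whenever $\langle\alpha_a,\lambda\rangle<0$.}
\smallskip

Taking fixed points of $\sZ$ in the same way gives $\Lambda=A/(v_a\mid a\in\CI)$. In particular, $R\to\Lambda$ is surjective.

\section{Parabolic determinants}

\ssec{} \label{setting}
The next definitions use only the following data:
\begin{itemize}
\item a split torus $T$ of dimension $r\geq1$, and an integer $d\geq r$;
\item non-zero characters $\alpha_a$ of $T$, indexed by a set $\CI$ with $N$ elements;
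\item power series $f_a\in\CO[\![x_1,\dots,x_d,v]\!]$ of weight $\alpha_a$, where the $x_i$ have weight $0$ and $v_a$ has weight $\alpha_a$.
\end{itemize}

Let $\CA\subset\CO[\![x,v]\!]$ be the direct sum of the weight spaces, and $B=\CA^T$. Let $\Xi\subset\mathbb N^\CI$ be the monoid of exponents of invariant monomials. Then $B$ is the completion of $\CO[x][\Xi]$ at its obvious maximal ideal. So it is flat over $\CO[\Xi]$, and by (E) it is a Cohen--Macaulay domain. Each weight space of $\CO[v]$ is a finite $\CO[\Xi]$-module, so $\CA=B\otimes_{\CO[\Xi]}\CO[v]$.

\ssec{} \label{def D}
For a cocharacter $\lambda$ of $T$, set $\CI_\lambda=\{a\mid\langle\alpha_a,\lambda\rangle>0\}$. A monomial of positive $\lambda$-weight is divisible by some $v_a$ with $a\in\CI_\lambda$. We can therefore write
$$f_b=\sum_{a\in\CI_\lambda}M^\lambda_{ba}\,v_a\qquad(b\in\CI_\lambda),$$
with $M^\lambda_{ba}\in\CA$ of weight $\alpha_b-\alpha_a$. Fix such a matrix and set $D_\lambda=\det(M^\lambda)$; if $\CI_\lambda$ is empty, $D_\lambda=1$. This element has weight $0$, so it lies in $B$. By Cramer's rule,
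\begin{equation} \label{Cramer}
D_\lambda\cdot v_a\in(f_b\mid b\in\CI)\qquad\text{for all }a\in\CI_\lambda .
\end{equation}

Let $\Sigma$ be a finite set of non-zero cocharacters such that each $\CI_\lambda$ with $\lambda\ne0$ contains some $\CI_\mu$ with $\mu\in\Sigma$. Set
$$C(f)=\bigl(\CA/(f_a\mid a\in\CI)\bigr)^T\big/(D_\mu\mid\mu\in\Sigma).$$

In our application $T=\sZ/\sZ_0$, and $\Sigma$ contains one cocharacter defining each $\sP\in\CP$. The condition on $\Sigma$ holds because a larger parabolic has a smaller nilradical. We write $D_\sP$ for the corresponding determinant, and set
$$C=R/(D_\sP\mid\sP\in\CP)=C(f)/(g_1,\dots,g_{d-r}).$$

\begin{prop} \label{D is L}
Let $z$ be a point of $\Spf A$ over a coefficient ring $S$, such that $v_a(z)=0$ whenever $\langle\alpha_a,\lambda\rangle\ne0$. Let $\fn$ be the nilradical for $\sP_\lambda$, made into a local system by $\rho_z$. Then $D_\lambda(z)=L(\fn)$, up to a unit.
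\end{prop}

\begin{proof}
Let $W$ be an $S$-module of finite length, and $S\oplus W$ the split square-zero extension. Consider the $(S\oplus W)$-points over a given $\lambda$-fixed point on which all functions of $\lambda$-weight $\leq0$ keep their values. We compute these for the three spaces in Lemma~\ref{slice}(1).

For $\Lift$ at $\rho_z$, we get the lifts into $\sP_\lambda$ with Levi component $\rho_z$. These are the cocycles $Z^1(\pi,\fn\otimes W)$. For $Y$ at $1$, we get $\fn\otimes W$, which accounts for the coboundaries.

For $\Spf A$ at $z$, we must give values in $W$ to the $v_a$ with $a\in\CI_\lambda$. A monomial of $\lambda$-weight $\leq0$ that involves one of them also involves a variable of negative weight, so it stays zero. Hence the only conditions come from the $f_b$ with $b\in\CI_\lambda$. We conclude that, functorially in $W$,
$$\ker\bigl(M^\lambda(z):W^{\CI_\lambda}\to W^{\CI_\lambda}\bigr)\simeq H^1(X,\fn\otimes W).$$

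The right-hand side is the kernel on $W$ of the matrix that defines $L(\fn)$. By the Yoneda lemma, the transposes of the two matrices have isomorphic cokernels. Their Fitting ideals are $(D_\lambda(z))$ and $(L(\fn))$.
\end{proof}

Two more assertions are needed. The first, proved in Sect.~\ref{proof CM}, is the main technical point.

\begin{thm} \label{CM}
In the setting of Sects.~\ref{setting} and \ref{def D}, let $h_1,\dots,h_{d+1-r}$ lie in the maximal ideal of $B$. Suppose that $C(f)/(h_1,\dots,h_{d+1-r})$ is non-zero and has finite length. Then the $h_i$ form a regular sequence in $C(f)$. In particular, $C(f)$ is Cohen--Macaulay.
\end{thm}

The second contains all the arithmetic, and is proved in Sect.~\ref{proof points}.

\begin{prop} \label{points} \hfill

\smallskip
\noindent{\em (1)} The ring $C/\varpi C$ has finite length. Hence $C$ is finite over $\CO$.

\smallskip
\noindent{\em (2)} A homomorphism of $\CO$-algebras $R\to\Ql$ factors through $C$ if and only if it is given by an irreducible lift.

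\smallskip
\noindent{\em (3)} The ring $C[1/\ell]$ is reduced.
\end{prop}

\ssec{Proof of Theorem~\ref{main}}
If $C\ne0$, then by Proposition~\ref{points}(1) we can apply Theorem~\ref{CM} to the sequence $g_1,\dots,g_{d-r},\varpi$. Thus in all cases $C$ is finite and free over $\CO$. By Proposition~\ref{points}(3), it embeds into the product of copies of $\Ql$ indexed by its $\Ql$-points. By Proposition~\ref{points}(2), this means that $C=\BT$.

Proposition~\ref{D is L}, applied to $A\to\Lambda$, identifies the image of $D_\sP$ with $L_\sP$. This proves (1). Tensoring with $\Lambda$ over $R$ gives (2). \qed

\section{Proof of Theorem~\ref{CM}} \label{proof CM}

We connect the given equations to monomial ones by a family, and show that the total space of the family is Cohen--Macaulay.

\ssec{}
Call a subset $F\subset\CI$ {\it stable} if it meets $\CI_\lambda$ for all $\lambda\ne0$. Equivalently, it meets $\CI_\mu$ for all $\mu\in\Sigma$. The set $\CI$ is stable, since otherwise some $D_\mu$ equals $1$ and $C(f)=0$.

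If $F$ is stable, the $\alpha_a$ with $a\in F$ lie in no closed half-space. So they span the rational character space, and satisfy a linear relation with all coefficients positive. Hence there is an invariant monomial $u_F$ whose support is exactly $F$, and the monoid $\Xi_F=\Xi\cap\mathbb N^F$ has rank $|F|-r$.

Let $B_F$ be the quotient of $B$ by the monomials not supported in $F$. It is the completion of $\CO[x][\Xi_F]$. By (E), it is a Cohen--Macaulay domain of dimension $d+1+|F|-r$.

\ssec{The family}
Introduce variables $s$ and $\eps_a$ $(a\in\CI)$, of weight $0$. Grade $\CA[\eps,s]$ by the degree in these variables. Set
$$f_a^+=\eps_av_a+sf_a,\qquad D^+_\mu=\det\bigl(\on{diag}(\eps_a)_{a\in\CI_\mu}+sM^\mu\bigr),$$
$$R^+=\bigl(\CA[\eps,s]/(f^+_a\mid a\in\CI)\bigr)^T,\qquad C^+=R^+/(D^+_\mu\mid\mu\in\Sigma).$$
Both rings are graded quotients of $B[\eps,s]$. We recover $C(f)$ from $C^+$ by setting $\eps=0$ and $s=1$. Let $C^0=C^+/sC^+$ and $e=d+1+N-r$.

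\begin{lem} \label{filtration}
The $B[\eps]$-module $C^0$ has a finite filtration whose subquotients are the rings $B_F[\eps_a\mid a\notin F]$, one for each stable $F$. In particular, its localization at $(\fm_B,\eps)$ is Cohen--Macaulay of dimension $e$.
\end{lem}

\begin{proof}
The ring $C^0$ is obtained by the flat base change $\CO[\Xi]\to B$ from a quotient of $\CO[\Xi][\eps]$ by a monomial ideal. This ideal is generated by the $\eps_av^n$ with $n\in\Xi$ and $n_a>0$, and by the products $\prod_{a\in\CI_\mu}\eps_a$.

For a monomial $v^n\eps^m$, set $F=\{a\mid m_a=0\}$. The monomial survives in the quotient if and only if $n$ is supported in $F$ and $F$ is stable.

The surviving monomials with $|F|\leq j$ span an ideal. In the associated graded module, those with a given $F$ span a direct summand. It is killed by the $\eps_a$ with $a\in F$ and by the $v^n$ not supported in $F$. Over $\CO[\Xi_F][\eps_a\mid a\notin F]$ it is free on the generator $\prod_{a\notin F}\eps_a$. This gives the filtration.

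Each subquotient is Cohen--Macaulay of dimension $(d+1+|F|-r)+(N-|F|)=e$, and this property passes to extensions.
\end{proof}

\begin{lem} \label{s regular}
The element $s$ is not a zero divisor in $C^+$.
\end{lem}

\begin{proof}
The elements $s$ and $\eps_av_a$ $(a\in\CI)$ form a regular sequence in $\CO[v,\eps,s]$, and so, by flatness, in $\CA[\eps,s]$. Hence $s$ followed by the $f_a^+$ is a regular sequence. Its terms are homogeneous of positive degree, so it stays regular when $s$ is moved to the end. Thus $s$ is not a zero divisor in $R^+$.

Let $F$ be stable. For each $\mu$, the monomial $u_F$ is divisible by some $v_a$ with $a\in\CI_\mu$. By Cramer's rule, $D^+_\mu u_F=0$ in $R^+$. Therefore $C^+[u_F^{-1}]=R^+[u_F^{-1}]$.

Let $J\subset C^+$ be the ideal of elements killed by a power of $s$. We have just shown that $J[u_F^{-1}]=0$ for every stable $F$. Since $C^+/J$ has no $s$-torsion, $J/sJ$ embeds into $C^0$. If it were non-zero, then by Lemma~\ref{filtration} one of its associated primes would be the annihilator of some $B_F[\eps_a\mid a\notin F]$. That prime does not contain $u_F$, a contradiction. So $J=sJ$. Since a power of $s$ kills $J$, we get $J=0$.
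\end{proof}

\ssec{End of the proof}
By the two lemmas, the localization of $C^+$ at $\mathfrak M_0=(\fm_B,\eps,s)$ is Cohen--Macaulay of dimension $e+1$. This ideal contains every proper homogeneous ideal. It follows that the graded ring $C^+$ is Cohen--Macaulay (\cite{BH}, Exercise 2.1.27).

The minimal primes of $C^+$ are homogeneous, so they lie in $\mathfrak M_0$. Hence they all have the same height in the catenary domain $B[\eps,s]$. In that domain, the maximal ideal $\mathfrak M_1=(\fm_B,\eps,s-1)$ has the same height as $\mathfrak M_0$. It lies on $\Spec C^+$ because $C(f)\ne0$. So $C^+_{\mathfrak M_1}$ is also Cohen--Macaulay of dimension $e+1$.

The sequence
$$\eps_a\ (a\in\CI),\quad s-1,\quad h_1,\dots,h_{d+1-r}$$
has $e+1$ terms. By assumption, the quotient of $C^+_{\mathfrak M_1}$ by it has finite length. So it is a system of parameters, and therefore a regular sequence. The quotient by its first $N+1$ terms is $C(f)$. \qed

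\section{Proof of Proposition~\ref{points}} \label{proof points}

\ssec{}
In this section $V$ is a coefficient ring that is a discrete valuation ring, of characteristic $0$ or $\ell$, with fraction field $K$. We freely replace it by finite extensions.

The {\it support} of a $V$-point $z$ of $\Spf A$ is the set $\{a\mid v_a(z)\ne0\}$. We call $z$ {\it balanced} if this is the support of an invariant monomial. In that case, a cocharacter that is non-negative on the $\alpha_a$ in the support vanishes on all of them. So the $\sZ$-orbit of $z$ over $K$ is closed.

\begin{lem} \label{balanced}
Every local homomorphism of $\CO$-algebras $y:R\to V$ is the restriction of a balanced point $z$, after a finite extension of $V$.
\end{lem}

\begin{proof}
Regard $y$ as a homomorphism from $B$. The set of $n\in\Xi$ with $y(v^n)\ne0$ is a face of $\Xi$. So it equals $\Xi\cap\mathbb N^F$, where $F$ is the support of some $n^0\in\Xi$. This face generates a saturated sublattice of $\BZ^F$. Hence there are $z_a\in K^\times$, for $a\in F$, such that $y(v^n)=\prod z_a^{n_a}$ on the face.

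Since $y$ is local, $\sum n_a\on{val}(z_a)>0$ for every non-zero $n$ in the face. By the Farkas lemma, there is a rational cocharacter $\mu$ with $\on{val}(z_a)+\langle\alpha_a,\mu\rangle>0$ for all $a\in F$. After extending $V$ and translating by the torus, we may assume that all $z_a$ lie in $\fm_V$. Put $z_a=0$ for $a\notin F$. We obtain a continuous homomorphism $z:\CO[\![x,v]\!]\to V$ extending $y$.

It kills the $g_i$. Suppose that $f_b(z)\ne0$. Then some monomial $v^n$ supported in $F$ has weight $\alpha_b$. For large $j$, the element $v^{jn^0-n}f_b$ lies in $B$, maps to zero in $R$, and does not vanish at $z$. This is impossible, so $z$ is a point of $\Spf A$.
\end{proof}

\begin{lem} \label{parabolics}
Let $z$ be a $V$-point of $\Spf A$ with support $F$. The parabolics of $\sG_{\ol K}$ containing the image of $\rho_z$ are the $\sP_\lambda$, where $\lambda$ is a cocharacter of $\sZ$ with $\langle\alpha_a,\lambda\rangle\geq0$ for all $a\in F$.
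\end{lem}

\begin{proof}
These subgroups contain the image by Sect.~\ref{attractors}. Conversely, let $\sQ$ be a parabolic containing it. We may assume $\sQ$ is defined over $K$. It extends over $V$, because the scheme of parabolics is proper.

The special fiber of $\sQ$ contains the image of $\br$. By (D), it is defined by a cocharacter $\lambda$ that centralizes $\br$. By \ref{regular}(ii), $\lambda$ takes values in $\sZ$. Since $\sG\to\sG/\sP_\lambda$ is smooth, $\sQ=g^{-1}\sP_\lambda g$ for some $g\in\wh\sG(V)$.

The lift $g\rho_zg^{-1}$ takes values in $\sP_\lambda$. By Sect.~\ref{attractors}, it equals $u\rho_{z'}u^{-1}$ with $u\in\wh\sP_\lambda(V)$. By Lemma~\ref{slice}(2), $u^{-1}g\in\wh\sZ(V)$. So $g\in\sP_\lambda(V)$ and $\sQ=\sP_\lambda$. The condition on $\lambda$ follows from Sect.~\ref{attractors}.
\end{proof}

\ssec{} \label{Levi}
Suppose that $z$ is balanced. Let $\sZ_z\subset\sZ$ be the largest subtorus killed by the $\alpha_a$ with $a\in F$, and let $\sL$ be its centralizer in $\sG$. Then $\rho_z$ takes values in $\sL$. By Lemma~\ref{parabolics}, every parabolic containing its image is $\sP_\lambda$ for a cocharacter $\lambda$ of $\sZ_z$, and so contains $\sL$. Thus $\rho_z$ is irreducible in $\sL$ over $K$.

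\ssec{Proof of point (1)}
Suppose that $C/\varpi C$ has positive dimension. Normalizing a one-dimensional quotient domain, we get a local homomorphism $y:C\to V=k'[\![u]\!]$ with infinite image. Let $z$ be a balanced point over $y$. The group $1+\fm_V$ is torsion-free, and its elements acquire roots of any order in finite extensions of $V$.

By (C), the group $\rho_z(\pi_1(\ol X))$ is finite. So some power $c=\rho_z(\phi)^j$, with $j\geq1$, centralizes the image of $\rho_z$ and lies in $\wh\sG(V)$. By Lemma~\ref{slice}(2), $c$ lies in $\wh\sZ(V)$ and fixes $z$. As $1+\fm_V$ is torsion-free, $c\in\wh\sZ_z(V)$. After extending $V$, write $c=t^j$ with $t\in\wh\sZ_z(V)$. The homomorphism
$$\rho'=\rho_z\cdot t^{-\deg}$$
reduces to $\br$ and has finite image $\Gamma$. It is irreducible in $\sL$ over $K$, because $t$ is central in $\sL$.

By (D), both $\rho'_K$ and $\br$ have closed conjugacy classes in $\on{Hom}(\Gamma,\sG)$, and the invariant-theoretic quotient of this scheme over $k$ is finite. The map from $\Spec V$ to that quotient is therefore constant. So $\rho'$ is a $V$-point of the closed orbit of $\br$. The orbit map is smooth, because the centralizer of $\br$ is smooth. Hence $g\rho'g^{-1}=\br$ for some $g\in\wh\sG(V)$.

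The element $t'=gtg^{-1}$ centralizes the constant lift $\br$. So it lies in $\wh\sZ(V)$, by Lemma~\ref{slice}(2). Thus $y$ is given by the $\sM$-valued lift $\br\cdot t'^{\,\deg}$. By Proposition~\ref{D is L}, all the $L_\sP$ vanish on this lift.

If $\alpha(t')\ne1$, then $\alpha(t')$ is transcendental over $k$. In that case $1-\alpha(t')\Fr$ is invertible on $H^\bullet(\ol X,\fg_{\alpha,\br})\otimes K$, so $L_\alpha$ does not vanish. Therefore each $\fn_\sP$ contains a weight $\alpha$ with $\alpha(t')=1$. These weights span the rational characters of $\sZ/\sZ_0$. By the normalization, the characters of $\sG$ are also trivial on $t'$. So $t'$ has finite order, that is, $t'=1$. Then $y$ takes values in $k$, a contradiction.

\ssec{Proof of point (2)} \label{weights}
By Lemma~\ref{slice}, an irreducible lift is conjugate to some $\rho_z$. By Sect.~\ref{attractors}, applied to $-\lambda$, the support of $z$ meets $\CI_\lambda$ for every non-central $\lambda$. By \eqref{Cramer}, all the $D_\sP$ vanish at $z$.

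Conversely, let $y:C\to\Ql$ be a homomorphism. By point (1) it takes values in some $V$ of characteristic $0$. Let $z$ be a balanced point over it. By Sect.~\ref{Levi} and (D), $\rho_z$ is completely reducible. So its composition with any representation of $\sG$ is semisimple, and hence, by (A), is a direct sum of pure local systems.

The decomposition by weights is compatible with tensor products. It therefore comes from a real cocharacter of a torus in $\sG$ centralizing $\rho_z$. The corresponding parabolic contains the image of $\rho_z$, and its nilradical is the part of $\fg$ of positive weight. Either this parabolic is proper, or $\fg$ is pure of weight $0$.

Suppose that $\rho_z$ is reducible. In both cases, its image lies in a maximal proper parabolic $\sP$ whose nilradical $\fn$ has weights $\geq0$. By Sect.~\ref{Levi}, $\sP$ belongs to $\CP$ and Proposition~\ref{D is L} applies to it. Consider, with coefficients in $K$, the exact sequence
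\begin{equation} \label{HS}
0\to H^0(\ol X,\fn)_{\Fr}\to H^1(X,\fn)\to H^1(\ol X,\fn)^{\Fr}\to0 .
\end{equation}
The right-hand term vanishes by (B). The left-hand term has the same dimension as $H^0(X,\fn)$, which vanishes by \ref{regular}(ii). Thus $L(\fn)\ne0$, and so $D_\sP(z)\ne0$. This contradicts the choice of $y$.

\ssec{Proof of point (3)}
Keep $y$ and $z$ as above. We now know that $\rho_z$ is irreducible. So $\fg$ is pure of weight $0$, and $H^0(X,\fg_K)=\on{Lie}(\sZ_0)_K$. The sequence \eqref{HS} for $\fg$ shows that $H^1(X,\fg_K)$ consists of the classes $\xi\cdot\deg$ with $\xi$ central. The normalization excludes all of these except $0$.

Let $\CA'=\CA/(f,g)$, so that $R=\CA'^{\,T}$. Let $\partial:\CA'\to K$ be an $\CO$-linear derivation at $z$. On each weight space it factors through the quotient by $\ker(R\to V)^2$. This quotient is a finite $\CO$-module, so $\partial$ is continuous on the weight space. After multiplying $\partial$ by a power of $\ell$, we may assume that the $\partial x_i$ and $\partial v_a$ lie in $V$. Then $z+\delta\partial$ defines a point of $\Spf A$ over $V[\delta]/(\delta^2)$.

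The corresponding cocycle is trivial in $H^1(X,\fg_K)$. After a further multiplication, it is the coboundary of an element of $\fg_V$. By Lemma~\ref{slice}(2), this element lies in $\fz_V$. So $\partial$ is tangent to the orbit of $z$.

It follows that this orbit, which is smooth, is an open subscheme of $\Spec(\CA'\otimes_\CO\Ql)$. It is also closed, since $z$ is balanced. Taking invariants, we see that $y$ is a reduced isolated point of $\Spec(R\otimes_\CO\Ql)$. This completes the proof of Proposition~\ref{points}. \qed

\section{Cusp forms}

\ssec{Proof of Theorem~\ref{GLn}}
We first show that $R$ is topologically generated by traces. The argument is the standard one with generalized matrix algebras (\cite{BC}, Chapter 1).

The map $\CO[\![\pi]\!]\to\prod_i\on{End}(\br_i)$ is surjective. Lift the matrix units of the target to a system of matrix units in $\CO[\![\pi]\!]$. Call a lift {\it adapted} if it sends them to the standard block-diagonal matrix units. Adapted lifts form a closed $\sZ$-stable formal subscheme $\Spf A'$ of $\Lift$. Every lift is $\wh\sG$-conjugate to an adapted one, so $R\to A'^{\,\sZ}$ is injective.

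The ring $A'$ is topologically generated by the matrix entries of the $\rho(p)$, $p\in\CO[\![\pi]\!]$. A monomial of weight $0$ in these entries is a product of cyclic monomials
$$\rho(p_1)_{i_1j_1}\,\rho(p_2)_{i_2j_2}\cdots\rho(p_c)_{i_cj_c},$$
where $j_\nu$ and $i_{\nu+1}$ lie in the same block for all $\nu$ modulo $c$. Inserting matrix units between the $p_\nu$ exhibits such a monomial as a trace. Hence the closed subalgebra of $R$ generated by traces maps onto $A'^{\,\sZ}$, and so equals $R$. By the Chebotarev theorem, the traces of Frobenius elements suffice.

An irreducible lift has determinant of finite order, by class field theory and the normalization. By (A), it gives an element of $\on{Cusp}(\br)$. Conversely, the local system attached to an element of $\on{Cusp}(\br)$ has semisimplified reduction $\br$, by the Brauer--Nesbitt theorem. After a ramified extension of coefficients it has a lattice with semisimple reduction, so it is a lift.

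Thus $\on{Cusp}(\br)$ is the set of $\Ql$-points of $\BT$. The coefficients of the Satake polynomials lie in $\BT$ and generate it, because $\BT$ is finite over $\CO$. Finally, the elements of $\CP$ are indexed by the proper non-empty subsets $J$. \qed

\ssec{Proof of Corollary~\ref{counting}(1)}
We may assume $a,b\geq1$. As in Sect.~\ref{two blocks}, the equations $f$ are $M_+v^+$ and $M_-v^-$, where the $M_\pm$ have entries in the maximal ideal of $B$. Let $m_\pm$ be square matrices of indeterminates, of sizes $a$ and $b$. Consider the graded ring
$$E=k[U,m_+,m_-]\big/\bigl(\textstyle\bigwedge^2U,\ m_+U,\ Um_-^{\sf T},\ \det m_+,\ \det m_-\bigr),$$
with all variables of degree $1$.

Setting the off-diagonal entries of $m_\pm$ to zero gives the monomial ring from the proof of Lemma~\ref{filtration}, reduced modulo $\varpi$. A stable set consists of $i\geq1$ variables $v^+$ and $j\geq1$ variables $v^-$. It contributes a polynomial ring over the Segre ring of $\mathbb P^{i-1}\times\mathbb P^{j-1}$, which has degree $\binom{i+j-2}{i-1}$. So the monomial ring has dimension $a+b-1$, and its multiplicity is the double sum in the corollary.

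Apply Theorem~\ref{CM} to the equations $m_\pm v^\pm$, with the entries of $m_\pm$ as the variables $x$. For the $h_i$, take $\varpi$, the off-diagonal entries, and a system of parameters of the monomial ring. We find that the off-diagonal entries form a regular sequence in $E$. So $E$ has dimension $a^2+b^2-1$ and the same multiplicity as the monomial ring.

By Theorem~\ref{main}, $\BT/\varpi\BT$ is the quotient of $\wh E[\![x_1,\dots,x_d]\!]$ by the entries of $m_\pm-M_\pm$ and by $g_1,\dots,g_{d-1}$. These form a system of parameters. The colength of such a system is at least the multiplicity. \qed

\ssec{Proof of Corollary~\ref{counting}(2)}
Let $T'$ be the maximal torus of $[\sG,\sG]$ contained in $\sM$, and $\Lambda'$ the ring of functions on its formal group over $k$. The lifts $\br\cdot t^{\deg}$, for $t\in\wh{T'}$, define a homomorphism $\Lambda\to\Lambda'$. It is surjective, because the map on tangent spaces is injective. It sends $L_\alpha$ to a unit multiple of $(\alpha-1)^{e_\alpha}$.

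Let $\beta_1,\beta_2,\dots$ be the list of roots in the corollary. By Theorem~\ref{main}(2), the ring
$$Q=\Lambda'\Big/\Bigl(\prod_{\langle\beta_i,\mu\rangle\ne0}(\beta_i-1)\ \Bigm|\ \mu\in\Sigma\Bigr)$$
is a quotient of $\BT/\varpi\BT$. Rings of this type are familiar from the theory of box splines, and their dimension is estimated by moving the hyperplanes into general position, as follows.

Choose multiplicatively independent elements $c_i\in1+uk[\![u]\!]$. Replace each $\beta_i-1$ by $\beta_i-c_i$ in $\Lambda'[\![u]\!]$. By Nakayama's lemma, the resulting quotient is generated by $\dim Q$ elements as a $k[\![u]\!]$-module. So it has at most $\dim Q$ geometric points over $k(\!(u)\!)$.

For each linearly independent sublist of length $r$, the equations $\beta_i=c_i$, with $i$ in the sublist, have a solution in $\wh{T'}$ over a finite extension of $k[\![u]\!]$. This solution is a point of the quotient, because no non-zero $\mu$ is orthogonal to the whole sublist. Different sublists give different points, since $r+1$ such equations would force a multiplicative relation among the $c_i$. \qed

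\end{document}
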